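\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand\RR{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\vol{\operatorname{vol}}
\newcommand\dom{\operatorname{dom}}
\newcommand\inte{\operatorname{int}}
\newcommand\sR{\mathsf R}
\newcommand\sW{\mathsf W}
\newcommand\sK{\mathsf K}
\newcommand\sS{\mathsf S}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}

\begin{document}

\title[The de Rham complex on real varieties]{Analysis of the de Rham complex on real singular varieties: A boundary model approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^p$-cohomology of a compact real algebraic, or subanalytic, set with isolated singularities is finite dimensional, in every degree and for every $1\le p\le\infty$. We also prove that its Hodge Laplacian has discrete spectrum and obeys Weyl's law. The first step is to find coordinates near a singular point in which the metric is diagonal and monomial on each of finitely many cubes, up to an arbitrarily small power of the distance to that point. This reduces the de Rham complex to a finite dimensional boundary model. The same coordinates give eigenvalue bounds for forms on nonsingular real algebraic sets of bounded degree.
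\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the de Rham complex of a compact real algebraic variety with isolated singularities, with the metric induced by the ambient space. We settle two questions that, to our knowledge, were open in every dimension greater than two. The $L^2$-cohomology of such a variety is finite dimensional, and its Hodge Laplacian has discrete spectrum. The first statement holds for $L^p$-cohomology for all $p$ (Theorem \ref{thm.finite}). The second comes with Weyl's law (Theorem \ref{thm.weyl}). Both hold for subanalytic sets.

We begin with the contents of the first half of the paper. Section \ref{sec.def} recalls what we need about subanalytic sets, including a theorem of Valette. It also introduces a quantitative form of the Poincar\'e lemma in which finitely many obstructions are allowed. Section \ref{sec.ex} fixes our assumptions and gives examples. Section \ref{sec.charts} constructs \emph{cubical charts}. These cut a ball into a fixed number of possibly very thin boxes, on each of which some given functions are almost constant. In Section \ref{sec.disc} we use these charts to replace forms by cochains.

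Earlier results on our two questions are of four kinds. For functions, discreteness and eigenvalue estimates go back to Gromov \cite{Gromov} and to Li and Tian \cite{LT}. For forms on cones and horns, variables can be separated, as in the work of Cheeger \cite{Cheeger} and Youssin \cite{Youssin}. Grieser \cite{Grieser} showed that these models describe all isolated singularities of real analytic surfaces. For complex varieties with isolated singularities, the $L^2$-cohomology is intersection cohomology \cite{HP,Ohsawa}. Grieser and Lesch \cite{GL}, using K\"ahler estimates of Pardon and Stern \cite{PS}, proved discreteness for these varieties outside the three middle degrees. Finally, Valette \cite{Vinfty,Vp} computed the $L^p$-cohomology of all bounded subanalytic manifolds when $p$ is large or close to $1$, with thresholds that depend on the manifold. For real varieties and $p=2$ there are no K\"ahler identities and no known normal form of the metric. There is no general comparison with intersection cohomology either; see \cite{BG,GL}.

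Our approach has a parallel in the work of Lauter and Nistor \cite{LN} on open manifolds, which builds on that of Melrose \cite{Melrose}. They attach to each end a model operator that is invariant under translation in the normal variable, and they deduce Fredholmness from the invertibility of the models. Their construction requires a Lie algebroid that describes the metric up to a constant factor, and none is known for a general singularity. We also use a model at each end, without constructing a groupoid. Let $r$ be the distance to the singular point. The de Rham operator is $r^{-1}$ times an operator on a cylindrical end, so there is a whole power of $r$ to spare. It is therefore enough to model the metric up to a factor $r^{-\eps}$. At that accuracy a model always exists, and it is the suspension of a finite cochain complex.

This is carried out in Section \ref{sec.model}. Section \ref{sec.coh} glues the local statements and proves finite dimensionality. Section \ref{sec.spec} contains the spectral results, among them a version for forms of Gromov's eigenvalue bound, with a loss of an arbitrarily small power of the reach (Theorem \ref{thm.uniform}). Section \ref{sec.app} gives applications. We do not treat non-isolated singularities.

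\section{Definable sets and differential forms\label{sec.def}}

By \emph{definable} we mean globally subanalytic. Semialgebraic sets and compact subanalytic sets are definable. A family of sets or maps is definable if its total space or total graph is. We usually omit the parameter of a family. Constants denoted $C$ or $c$ may depend on the family and on a given $\eps>0$. They never depend on the parameter or on the exponent $p\in[1,\infty]$.

We use the following standard facts \cite{vdD,DM,YC}.
\begin{itemize}
\item[(D1)] A definable function $f$ on $(0,1)$ is $C^1$ near $0$, and it either vanishes near $0$ or is asymptotic to $cr^a$ with $c\ne0$. If $f$ is bounded, then $rf'(r)\to0$. A definable subset of $(0,1)$ that accumulates at $0$ contains an interval $(0,r_0)$. A definable map on an open set is $C^1$ on a dense open definable subset. A definable family of nonempty sets has a definable section.
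\item[(D2)] If $F:(0,1)\times Q\to\RR^m$ is definable and each $F(r,\cdot)$ is continuous, then $F$ is continuous on $(0,r_0)\times Q$ for some $r_0>0$.
\item[(D3)] Consider a definable family of sets of dimension at most $n$, and let $0<\ell\le b$. An $\ell$-separated subset of a member of the family has at most $C(b/\ell)^n$ points in any ball of radius $b$.
\end{itemize}

We also need the regular vector theorem, in its version for families.

\begin{theorem}[Valette \cite{Vtri,Vreg}]\label{thm.valette}
Let $(S_t)$ be a definable family of subsets of $\RR^m$ with empty interior. There are a definable family of uniformly bi-Lipschitz homeomorphisms $G_t$ of $\RR^m$, an integer $J$, and definable families of uniformly Lipschitz functions $\xi_{1,t}\le\dots\le\xi_{J,t}$ on $\RR^{m-1}$, such that $G_t(S_t)$ lies in the union of the graphs of the $\xi_{j,t}$.
\end{theorem}

Let $M$ be a Riemannian manifold. Exterior derivatives are taken in the sense of distributions. They commute with pull-back by locally bi-Lipschitz homeomorphisms, on forms $\alpha$ such that $\alpha$ and $d\alpha$ are locally integrable \cite{GKS}. We write $Z^q_p(M)$ for the space of closed $L^p$ forms of degree $q$. The \emph{$L^p$-cohomology} $H^q_{(p)}(M)$ is the quotient of $Z^q_p(M)$ by the subspace of those elements that have a primitive in $L^p$.

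\begin{definition}\label{def.solv}
Let $A\subset A'$ be open subsets of $M$. The pair $(A,A')$ is \underline{$(s,\nu)$-solvable} if the following holds for all $p$ and $q$. There are a subspace of $Z^q_p(A')$ of codimension at most $\nu$ and a linear map $z\mapsto v$ on that subspace such that
$$
dv=z \text{ on } A,\qquad \|v\|_{L^p(A)}\le s\,\|z\|_{L^p(A')}.
$$
For $q=0$ this means that $z=0$ on $A$.
\end{definition}

Enlarging $A'$ preserves this property. Passing to a uniformly equivalent metric multiplies $s$ by a constant. A dilation by $\ell$ multiplies $s$ by $\ell$.

Now let $M\subset\RR^m$ be a smooth submanifold of codimension $k\ge1$. The \emph{local reach} $\tau_M(x)$ at $x\in M$ is the supremum of the radii $s$ such that every point of $B(x,s)$ has exactly one nearest point in $\overline M$, and that point lies in $M$. We denote the nearest point map by $\pi$. The function $\tau_M$ is positive, and $\tau_M(x')\ge\tau_M(x)-|x-x'|$. It is definable if $M$ is. For an open set $A\subset M$ and a positive function $\eta$ on $A$, put
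$$
T(A,\eta)=\{x+\mathbf n:\ x\in A,\ \mathbf n\perp T_xM,\ |\mathbf n|<\eta(x)\}.
$$
The next lemma lets us work on open subsets of $\RR^m$ instead of $M$.

\begin{lemma}\label{lem.tube}
Let $\eta$ be smooth, with $\eta\le\tau_M/2$ and $|d\eta|\le1$. Then $T=T(A,\eta)$ is open. There is a linear map $\Pi$ from forms on $T$ to forms on $A$ that commutes with $d$ and satisfies $\Pi\pi^*=1$. Moreover, with $C=C(m)$,
$$
\|\eta^{-k/p}\pi^*z\|_{L^p(T)}\le C\|z\|_{L^p(A)},\qquad
\|\Pi\alpha\|_{L^p(A)}\le C\|\eta^{-k/p}\alpha\|_{L^p(T)}.
$$
\end{lemma}

\begin{proof}
By \cite[Theorem 4.8]{Federer}, we have $\pi(x+\mathbf n)=x$ for $|\mathbf n|<\tau_M(x)$, and the principal curvatures of $M$ are bounded by $1/\tau_M$. Hence $(x,\mathbf n)\mapsto x+\mathbf n$ is a diffeomorphism onto $T$. Its differential and the inverse of its differential are bounded by $2$, for the metric defined by the normal connection. This gives the first estimate.

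Consider the tautological bundle over the Grassmannian of $k$-planes in $\RR^m$. Choose a Thom form on it, with values in its orientation bundle and with compact support in the open unit disc bundle \cite{BT}. Let $\Theta$ be its pull-back by the map $x+\mathbf n\mapsto((T_xM)^\perp,\mathbf n/\eta(x))$. The differential of this map is bounded by $C/\eta$, so $|\Theta|\le C\eta^{-k}$. Define $\Pi\alpha$ as the integral of $\alpha\wedge\Theta$ over the fibers of $\pi$. Then $\Pi$ commutes with $d$ and $\Pi\pi^*=1$. H\"older's inequality on the fibers gives the second estimate.
\end{proof}

\section{Examples I: Isolated singularities\label{sec.ex}}

The following notation is in force whenever $X$ or $\Sigma$ appears.

\medskip
\noindent{\bf Assumptions.} {\em $X\subset\RR^N$ is compact and definable, and $\Sigma\subset X$ is finite and nonempty. The set $M=X\smallsetminus\Sigma$ is dense in $X$ and is a smooth submanifold without boundary, of dimension $n$ with $1\le n<N$. It carries the induced metric, and $r=\dist(\cdot,\Sigma)$.}
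\medskip

The sets $\{r\ge t\}\subset M$ are compact. Applying (D1) to the minimum of $\min(\tau_M,1)$ on them, we obtain constants $c$ and $\kappa$ with
\begin{equation}\label{eq.loj}
\tau_M\ge c\,r^{\kappa}\quad\text{on }M.
\end{equation}
The examples below describe $M$ near one point of $\Sigma$.

\begin{example}\label{ex.horn} {\em Cones and horns:}\
Let $Y$ be a compact algebraic submanifold of a Euclidean space and let $a\ge1$ be rational. On $\{(t,t^ay):t>0,\ y\in Y\}$ the metric is equivalent to $dt^2+t^{2a}g_Y$ for small $t$. The hypersurface $|x|^{2a}=|y|^{2b}$ in $\RR^i\times\RR^j$, with integers $a>b\ge1$, gives a similar metric with two spheres that shrink at different rates. Grieser and Lesch \cite{GL} showed that the minimal and maximal extensions of $d$ can differ on it.
\end{example}

\begin{example}\label{ex.neck} {\em A pinched neck:}\
The hypersurface $x^2+y^2=z^2(t^2-z^2)+t^6$ in $\RR^4$ is singular only at $0$. Its slice at a small $t>0$ is a surface of revolution. At $|z|=t^\theta$, for $1<\theta\le2$, the radius of this surface is comparable to $t^{1+\theta}$. Thus a whole interval of rates occurs. Our charts will replace it by finitely many rates, with an error $\eps$.
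\end{example}

\begin{example}\label{ex.beads} {\em A set that is not definable:}\
Rotate the graph of a smooth positive function on $(0,1)$ around the axis. Let the function equal $16^{-j}$ on an interval of length $2^{-j}/10$ centered at $2^{-j}$, and let it be comparable to $2^{-j}$ on most of the gap before the next such interval. Take a test function that equals $1$ on the $j$th bead and falls linearly to $0$ along the two adjacent necks. Its Rayleigh quotient is $O(2^{-j})$. Hence $0$ lies in the essential spectrum, and the range of $d$ is not closed. So our results need a tameness hypothesis, even for surfaces.
\end{example}

\section{Cubical charts\label{sec.charts}}

A \emph{box} is a set $Q=\prod_{i=1}^m[0,k_i]$ with positive integers $k_i$. A \emph{cube} is a closed unit cube with integer vertices. We say that a positive function on a subset of $\RR^m$ is \emph{$\Lambda$-slow} if its values at $y$ and $\tilde y$ differ by a factor of at most $\Lambda$ whenever $|y-\tilde y|_\infty\le2$.

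The induction in the next proof follows the one in Valette's Lipschitz triangulation theorem \cite{Vtri}. The additions are the level sets $\eta^{l/L}$ and the graded subdivision. They make the metric almost constant on neighboring cubes while the number of cubes stays fixed.

\begin{proposition}\label{prop.chart}
Let $\eta\in(0,1]$ be a definable function of a parameter. Let $f_1,\dots,f_e:\RR^m\to[\eta,\infty)$ be definable families of uniformly Lipschitz functions, with $f_i(0)$ uniformly bounded. Let $\eps,R>0$. Then there are a box $Q$, independent of the parameter, and definable families of maps $\Phi:Q\to B(0,C)$ and functions $h_1,\dots,h_m:Q\to(0,C]$ with the following properties.

(i) $\Phi$ is injective and $C$-Lipschitz, its inverse is $C\eta^{-m}$-Lipschitz, and $\Phi(\inte Q)\supset B(0,R)$.

(ii) Almost everywhere, $C^{-1}\sum h_i^2dy_i^2\le|d\Phi|^2\le C\sum h_i^2dy_i^2$.

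(iii) The functions $h_i$ and $f_i\circ\Phi$ are $C\eta^{-\eps}$-slow.
\end{proposition}

\begin{proof}
We use induction on $m$, the case $m=0$ being empty. Fix an integer $L\ge3/\eps$. Let $S$ be the union of the boundaries of the open sets $\{f_i<\eta^{l/L}\}$, for $0\le l\le L$. It has empty interior. Apply Theorem \ref{thm.valette} and normalize so that $G(0)=0$. The statement is unaffected by such a change of coordinates, provided that we enlarge $R$. So we may assume that $S$ lies in the graphs of $\xi_1\le\dots\le\xi_J$.

Replace $\xi_j$ by $\max(-R,\min(\xi_j,R))$, and put $\xi_0=-R$ and $\xi_{J+1}=R$. Write $x=(x',x_m)$. The open segment $\{x'\}\times(\xi_j(x'),\xi_{j+1}(x'))$ does not meet $S$. On it, $f_i$ therefore stays between two consecutive levels $\eta^{l/L}$, or stays above $1$. For $x'$ in a bounded set, we conclude that
\begin{equation}\label{eq.segment}
f_i\text{ varies by a factor of at most }C\eta^{-1/L}\text{ on }\{x'\}\times[\xi_j(x'),\xi_{j+1}(x')].
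\end{equation}

Next we widen each band by $\eta$ and subdivide it. For $0\le j\le J$ and $0\le l\le2L$, put
$$
g_j=\xi_{j+1}-\xi_j+\eta,\qquad
\omega_{j,l}=\eta\Big(\frac{g_j}{\eta}\Big)^{1-|l-L|/L},\qquad
w_{j,l}=\frac{g_j\,\omega_{j,l}}{\sum_{l'}\omega_{j,l'}}.
$$
We have $\eta\le\omega_{j,l}\le g_j=\omega_{j,L}$. Therefore
$$
\frac{\omega_{j,l}}{2L+1}\le w_{j,l}\le\omega_{j,l},\qquad \sum_lw_{j,l}=g_j.
$$
As a function of $g_j$, the width $w_{j,l}$ has logarithmic derivative at most $2/g_j$ in absolute value. Since $w_{j,l}\le g_j$, it is uniformly Lipschitz in $x'$.

List the $w_{j,l}$ in lexicographic order. There are $k_m=(J+1)(2L+1)$ of them. Two consecutive terms with the same $j$ differ by a factor of at most $C\eta^{-1/L}$. The terms $w_{j,2L}$ and $w_{j+1,0}$ are both comparable to $\eta$.

Apply the induction hypothesis, with exponent $1/L$, to the functions $g_j$ and $f_i(\cdot,\xi_j(\cdot))$ on $\RR^{m-1}$. We obtain $Q'$, $\Phi'$ and $h_1,\dots,h_{m-1}$. Let $Q=Q'\times[0,k_m]$. For $y=(y',y_m)\in Q$, put $x'=\Phi'(y')$. Let $h_m(y)$ be the term of our list with index $\max(1,\lceil y_m\rceil)$, evaluated at $x'$. Define
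$$
\Phi(y)=(x',x_m),\qquad x_m=-R+\int_0^{y_m}h_m(y',t)\,dt.
$$
The coordinate $x_m$ is uniformly Lipschitz in $x'$, and $\eta/C\le h_m\le C$. This gives (i). Also $dx_m-h_m\,dy_m$ is bounded by $C|dx'|$, which gives (ii).

It remains to check (iii). Moving $y_m$ by at most $2$ changes $h_m$ by a factor of at most $C\eta^{-2/L}$. Moving $y'$ by at most $2$ changes each $g_j$, and hence $h_m$, by a factor of at most $C\eta^{-1/L}$.

Now let $y_m$ lie in the $j$th block $[j(2L+1),(j+1)(2L+1)]$. Then $x_m$ is within $(J+1)\eta$ of $[\xi_j(x'),\xi_{j+1}(x')]$. The function $f_i$ is Lipschitz and at least $\eta$. By \eqref{eq.segment}, $f_i(\Phi(y))$ thus agrees with both $f_i(x',\xi_j(x'))$ and $f_i(x',\xi_{j+1}(x'))$ up to a factor $C\eta^{-1/L}$. Two points at distance at most $2$ lie in equal or adjacent blocks, so they can be compared through the same graph. The induction hypothesis then shows that $f_i\circ\Phi$ is $C\eta^{-3/L}$-slow.
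\end{proof}

\section{Forms and cochains\label{sec.disc}}

We use an averaged version of the de Rham and Whitney maps \cite{Whitney}. On $\RR$, subdivided at the integers, put
$$
(\sR u)(j)=\int_{j-1/2}^{j+1/2}u,\qquad
(\sR\alpha)([j,j+1])=\int_{-1/2}^{1/2}\Big(\int_{j+t}^{j+1+t}\alpha\Big)dt
$$
for functions $u$ and $1$-forms $\alpha$. Let $\sW$ send a $0$-cochain to its piecewise linear interpolation. Let it send a $1$-cochain $\phi$ to the form equal to $\phi([j,j+1])\,dy$ on $(j,j+1)$. Both maps intertwine $d$ with the coboundary $\delta$. Put $\sK(du)=u-\sW\sR u$, which does not depend on the primitive $u$, and let $\sK$ vanish on functions. Then $d\sK+\sK d=1-\sW\sR$. On $[j,j+1]$ we have $|\sK\alpha|\le\int_{j-1/2}^{j+3/2}|\alpha|$.

On $\RR^m$ we take graded tensor products. We keep the names $\sR$ and $\sW$ for $\sR^{\otimes m}$ and $\sW^{\otimes m}$, and we write $\sK$ for $\sum_i(\sW\sR)^{\otimes(i-1)}\otimes\sK\otimes1^{\otimes(m-i)}$. Then
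\begin{equation}\label{eq.homotopy}
d\sK+\sK d=1-\sW\sR.
\end{equation}
By mollification, this holds whenever $\alpha$ and $d\alpha$ are locally integrable.

Let $Y$ be a finite union of cubes, and let $Y^*$ be its open $1$-neighborhood for the norm $|\cdot|_\infty$. The values of $\sK\alpha$ on $Y$, and of $\sR\alpha$ on the cells of $Y$, depend only on $\alpha$ in the $1/2$-neighborhood of $Y$. Thus \eqref{eq.homotopy} holds on $\inte Y$ for forms defined on $Y^*$.

For the metric $\sum h_i^2dy_i^2$, the $L^p$ norm of $\alpha=\sum\alpha_Idy_I$ is equivalent to $\sum_I\|w_I\alpha_I\|_{L^p(dy)}$, where
$$
w_I=\prod_{i\in I}h_i^{-1}\prod_{i=1}^mh_i^{1/p}.
$$
If $\sigma$ is a cell of $Y$ that extends in the directions $I$, we let $w_\sigma$ be the value of $w_I$ at its center.

\begin{lemma}\label{lem.weights}
Suppose that the $h_i$ are $\Lambda$-slow on $Y^*$ and bounded by $\bar h$. Then, for the metric $\sum h_i^2dy_i^2$ and with $C=C(m)$,
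\begin{gather*}
\|\sK\alpha\|_{L^p(Y)}\le C\bar h\Lambda^{2m}\|\alpha\|_{L^p(Y^*)},\qquad
w_\sigma|(\sR\alpha)(\sigma)|\le C\Lambda^{2m}\|\alpha\|_{L^p(Y^*)},\\
\|\sW\phi\|_{L^p(Y)}\le C\Lambda^{2m}\sum_\sigma w_\sigma|\phi(\sigma)|.
\end{gather*}
\end{lemma}

\begin{proof}
For the standard metric, the three operators are bounded from the $1$-neighborhood of a cube to that cube, uniformly in $p$. The maps $\sR$ and $\sW$ preserve the index set $I$. The $I$-component of $\sK\alpha$ depends only on the components $\alpha_{I\cup\{i\}}$ with $i\notin I$. Each $w_I$ is $\Lambda^m$-slow, and $w_I=h_iw_{I\cup\{i\}}$. Compare the weights with their values at the center of each cube or cell, and sum over the cubes.
\end{proof}

We can now solve the equation $dv=z$ away from the singular points. For $A\subset M$, let $A^\tau=\{x\in M:\dist(x,A)<\tau\}$.

\begin{proposition}\label{prop.local}
Consider a definable family of pairs $(M,A)$, where $M\subset\RR^m$ is a smooth submanifold of codimension $k\ge1$ and $A\subset M$ is open. Let $\eps>0$. Suppose that $A$ lies in a ball of radius $\ell$, that $0<\tau\le\ell$, and that $\tau_M\ge\tau$ on $A$. Then $(A,A^\tau)$ is $(C\ell(\ell/\tau)^\eps,C)$-solvable.
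\end{proposition}

\begin{proof}
Add translations and dilations to the parameters. We may then assume that $\emptyset\ne A\subset B(0,1)$ and $\ell=1$. We may also assume $\eps\le1/2$. Add a further free parameter $\eta\in(0,1]$, and apply Proposition \ref{prop.chart} with $R=2$ to $f=\dist(\cdot,A)+\eta$.

Let $Y$ be the union of the cubes of $Q$ on which $\min f\circ\Phi\le2\eta$. On $Y^*\cap Q$ we have $f\circ\Phi\le\eta':=2C\eta^{1-\eps}$. Now choose $\eta=c\tau^2$, with $c$ so small that $\eta'\le\tau/8$. Then $\Phi(Y^*\cap Q)\subset B(0,2)$. So $Y^*$ does not meet $\partial Q$, and hence $Y^*\subset Q$. By construction,
$$
T(A,\eta)\subset\Phi(\inte Y),\qquad \Phi(Y^*)\subset T(A^{\tau/4},\eta').
$$
Lemma \ref{lem.tube} applies to both tubes, because $\tau_M\ge3\tau/4$ on $A^{\tau/4}$.

For $z\in Z^q_p(A^\tau)$, let $\alpha=\Phi^*\pi^*z$ on $Y^*$. Require that $\sR\alpha$ vanish on the cells of $Y$. The number of these linear conditions is at most the number of cells of $Q$. Then $\alpha=d\sK\alpha$ on $\inte Y$ by \eqref{eq.homotopy}, so $v=\Pi(\Phi^{-1})^*\sK\alpha$ satisfies $dv=z$ on $A$. Lemmas \ref{lem.tube} and \ref{lem.weights} give
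$$
\|v\|_{L^p}\le C(\eta'/\eta)^{k/p}\eta^{-2m\eps}\|z\|_{L^p}\le C\tau^{-6m\eps}\|z\|_{L^p}.
$$
Since $\eps$ is arbitrary, the result follows.
\end{proof}

\section{The boundary model\label{sec.model}}

We return to the assumptions of Section \ref{sec.ex} and solve $dv=z$ near a singular point.

\begin{theorem}\label{thm.tip}
Let $\eps>0$ and $x_0\in\Sigma$. For all sufficiently small $\rho$, the pair $(M\cap B(x_0,\rho),M\cap B(x_0,2\rho))$ is $(C\rho^{1-\eps},C)$-solvable.
\end{theorem}

We first prove two lemmas. Take $x_0=0$ and replace $M$ by the graph $\{(|x|,x):x\in M\}\subset\RR\times\RR^N$. This changes the metric by a factor of at most $2$. In this section $r$ denotes the first coordinate, $M_\rho=M\cap\{r<\rho\}$, and $k=N+1-n\le N$ is the codimension. By (D1), there is an integer $\kappa\ge2$ such that $\tau_M\ge r^\kappa$ for small $r$. We fix $\eps\le1/4$ and put $\eta=r^{2\kappa+1}$.

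\begin{lemma}\label{lem.end}
There are $r_0>0$, a finite union of cubes $Y\subset\RR^N$, a locally bi-Lipschitz open embedding $\Psi:(0,r_0)\times Y^*\to\RR\times\RR^N$ that preserves $r$, and positive definable functions $H_i(r,y)\le Cr$, with the following properties.

(i) The pull-back of the Euclidean metric by $\Psi$ is uniformly equivalent to $dr^2+\sum H_i^2dy_i^2$.

(ii) Each $H_i(r,\cdot)$ is $Cr^{-2\kappa\eps}$-slow.

(iii) With $\eta'=Cr^{-2\kappa\eps}\eta$, and for small $\rho$,
$$
T(M_\rho,\eta)\subset\Psi\big((0,\tfrac32\rho)\times\inte Y\big),\qquad
\Psi\big((0,\tfrac32\rho)\times Y^*\big)\subset T(M_{2\rho},\eta').
$$
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop.chart} with parameter $r$, lower bound $r^{2\kappa}$, and $R=2$, to
$$
f_r(x)=r^{-1}\dist((r,rx),M)+r^{2\kappa}.
$$
We obtain $Q$, $\Phi(r,\cdot)$ and $h_i(r,\cdot)$. Put $\Psi(r,y)=(r,r\Phi(r,y))$ and $H_i=rh_i$. Then (ii) is clear. By (D2), $\Phi$ is continuous for small $r$.

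We claim that $r|\partial_r\Phi|\le1$ for small $r$, on the dense open set where $\Phi$ is $C^1$. Suppose not. By (D1), there is a definable arc $(r,y(r))$ in that set, defined for small $r$, along which $r|\partial_r\Phi|>1$. Both $y(r)$ and $\Phi(r,y(r))$ are bounded, and $|\partial_y\Phi|\le C$. By (D1) again,
$$
r\,\partial_r\Phi=r\frac{d}{dr}\Phi(r,y(r))-\partial_y\Phi\cdot ry'(r)\longrightarrow0.
$$
This contradiction proves the claim.

It follows that $\partial_r\Psi$ is bounded. Together with Proposition \ref{prop.chart}(ii), this gives (i). A generic segment meets the complement of the $C^1$ locus in finitely many points, so $\Psi$ is locally Lipschitz. Its inverse is locally Lipschitz by Proposition \ref{prop.chart}(i). It is open by invariance of domain.

Let $Y$ be the union of the cubes of $Q$ on which $\min f_r\circ\Phi(r,\cdot)\le3r^{2\kappa}$. For each cube this is a definable condition on $r$. Hence $Y$ does not depend on $r$, for $r$ small. A point $(r,rx)$ of $T(M_\rho,\eta)$ has $|x|<2$ and $f_r(x)\le3r^{2\kappa}$, which gives the first inclusion in (iii).

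On $Y^*\cap Q$ we have $f_r\circ\Phi\le Cr^{2\kappa(1-\eps)}$. The corresponding points $\Psi(r,y)$ lie within $Cr^{2\kappa(1-\eps)+1}=o(r^\kappa)$ of $M$. In particular $|\Phi|<2$ there, so $Y^*\subset Q$ as before. The second inclusion follows.
\end{proof}

The second lemma inverts the model operator. It is Hardy's inequality, with enough freedom in the weight to avoid the critical exponent.

\begin{lemma}\label{lem.hardy}
Let $\mu\in\RR$ and $0\le\gamma\le1/4$. Every $g$ with $r^{\mu+\gamma}g\in L^p(0,\rho)$ has a primitive $\mathsf Jg$, depending linearly on $g$, such that
$$
\|r^{\mu-\gamma}\mathsf Jg\|_{L^p(0,\rho)}\le4\rho^{1-2\gamma}\|r^{\mu+\gamma}g\|_{L^p(0,\rho)}.
$$
\end{lemma}

\begin{proof}
The interval $[\mu+\gamma-1,\mu-\gamma]$ has length at least $1/2$. Choose $\beta$ in it with $|\beta+1/p|\ge1/4$. In the variable $t=\log r$, the operator $r\partial_r$ on $r^{-\beta}L^p(0,\infty)$ is isometrically conjugate to $\partial_t-(\beta+1/p)$ on $L^p(\RR)$. This translation invariant operator is invertible. Its inverse is convolution with a one-sided exponential of $L^1$ norm at most $4$. Extending $g$ by zero, we obtain a primitive with $\|r^\beta\mathsf Jg\|\le4\|r^{\beta+1}g\|$. On $(0,\rho)$ we have $r^{\mu-\gamma}\le\rho^{\mu-\gamma-\beta}r^\beta$ and $r^{\beta+1}\le\rho^{\beta+1-\mu-\gamma}r^{\mu+\gamma}$, and the estimate follows.
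\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.tip}]
Put $\gamma=4N\kappa\eps$, and take $\eps$ so small that $2\gamma\le1/4$. For forms on $(0,\frac32\rho)\times Y^*$ or on $(0,\frac32\rho)\times Y$, write
$$
\|\alpha\|_\beta=\|r^\beta\eta^{-k/p}\alpha\|_{L^p},
$$
using the metric $dr^2+\sum H_i^2dy_i^2$. On our tubes, $r$ and $r\circ\pi$ are comparable.

Let $z\in Z^q_p(M_{2\rho})$ and $\alpha=\Psi^*\pi^*z=\alpha_0+dr\wedge\alpha_1$. Lemma \ref{lem.tube} for the tube of radius $\eta'$ gives $\|\alpha\|_\gamma\le C\|z\|_{L^p}$. Let $\sR$, $\sW$ and $\sK$ act in the variable $y$, with $\sK$ anticommuting with $dr$. They commute with $\partial_r$, so \eqref{eq.homotopy} holds for the full exterior derivative. Hence, over $\inte Y$,
$$
\alpha=d\sK\alpha+\sW\phi_0+dr\wedge\sW\phi_1,\qquad \phi_i=\sR\alpha_i.
$$
We apply Lemma \ref{lem.weights} for each fixed $r$, with $\bar h=Cr$ and $\Lambda^{2N}=Cr^{-\gamma}$. It gives
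\begin{equation}\label{eq.K}
\|\sK\alpha\|_0\le C\rho^{1-2\gamma}\|z\|_{L^p}.
\end{equation}

The functions $\phi_0$ and $\phi_1$ take values in the finite dimensional space $V$ of cochains of $Y$. This space, with the differential $dr\wedge\partial_r+\delta$, is our boundary model. Since $\alpha$ is closed,
\begin{equation}\label{eq.closed}
\partial_r\phi_0=\delta\phi_1.
\end{equation}
For a cell $\sigma$ of $Y$, the weight $\eta^{-k/p}w_\sigma(r)$ is a product of real powers of positive definable functions of $r$. By (D1), it is comparable to $r^{\mu(\sigma)}$ for some real $\mu(\sigma)$. Lemma \ref{lem.weights} therefore gives, for any $V$-valued function $\psi$,
$$
\|r^{\mu(\sigma)+2\gamma}\phi_1(\sigma)\|_{L^p}\le C\|z\|_{L^p},\qquad
\|\sW\psi\|_0\le C\sum_\sigma\|r^{\mu(\sigma)-2\gamma}\psi(\sigma)\|_{L^p}.
$$
Define $\psi(\sigma)=\mathsf J\phi_1(\sigma)$, using Lemma \ref{lem.hardy} with the exponents $\mu(\sigma)$ and $2\gamma$. Then $\partial_r\psi=\phi_1$ and
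\begin{equation}\label{eq.W}
\|\sW\psi\|_0\le C\rho^{1-4\gamma}\|z\|_{L^p}.
\end{equation}

By \eqref{eq.closed}, the difference $\phi_0-\delta\psi$ does not depend on $r$. It is thus an element of $V$, and it depends linearly on $z$. It vanishes on a subspace of codimension at most $\dim V$. On that subspace $\alpha=d(\sK\alpha+\sW\psi)$. So
$$
v=\Pi(\Psi^{-1})^*(\sK\alpha+\sW\psi)
$$
satisfies $dv=z$ on $M_\rho$, where $\Pi$ is the map associated with $T(M_\rho,\eta)$. Lemma \ref{lem.tube}, \eqref{eq.K} and \eqref{eq.W} give $\|v\|_{L^p}\le C\rho^{1-4\gamma}\|z\|_{L^p}$. Since $\kappa$ does not depend on $\eps$, we can make $\gamma$ arbitrarily small.
\end{proof}

\section{$L^p$-cohomology\label{sec.coh}}

We glue local primitives by Weil's \v Cech--de Rham argument \cite{BT}. McGowan \cite{McGowan} used this argument to bound eigenvalues in a similar way.

\begin{lemma}\label{lem.glue}
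Let $M$ have dimension $n$. Let $U_i^0\supset\dots\supset U_i^{n+1}$, for $i$ in a finite set $\mathcal I$, be open subsets of $M$. Suppose that each $U_i^0$ meets at most $C_0$ of the sets $U^0_{i'}$. Let $(\chi_i)$ be a partition of unity on an open set $A$, subordinate to $(A\cap U_i^{n+1})$, with $|d\chi_i|\le C_0/\ell$. For a tuple $I$ of indices, put $U_I^j=\bigcap_{i\in I}U_i^j$.

Suppose that $\Lambda\ge1$ and that $(U_I^{j+1},U_I^j)$ is $(\Lambda\ell,\nu)$-solvable for all $j\le n$ and all tuples of length at most $n+1$. Then $(A,\bigcup U_i^0)$ is $(C\Lambda^n\ell,C\nu|\mathcal I|)$-solvable, where $C=C(n,C_0)$.
\end{lemma}

\begin{proof}
Let $\check\delta$ be the \v Cech differential on ordered tuples. We give \v Cech cochains the $\ell^p$ sum of the $L^p$ norms of their components. Let $z$ be closed of degree $q$, and put $c^0=(z|_{U_i^0})$.

Suppose that $c^j$ is a $j$-cochain of closed $(q-j)$-forms on the sets $U_I^j$, with $\check\delta c^j=0$ and $j<q$. After imposing at most $C\nu|\mathcal I|$ linear conditions, we find $v^j$ on the sets $U_I^{j+1}$ with $dv^j=c^j$. Then $c^{j+1}=\check\delta v^j$ has the same properties as $c^j$. The last cochain $c^q$ consists of closed functions. After as many further conditions, it vanishes on the sets $U_I^{q+1}$. This finishes the proof if $q=0$. In general,
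$$
\|c^j\|\le C(\Lambda\ell)^j\|z\|,\qquad\|v^j\|\le C(\Lambda\ell)^{j+1}\|z\|.
$$

Restrict everything to the sets $A\cap U_I^{n+1}$, and put $(\sS c)_I=\sum_i\chi_ic_{iI}$. Then $\check\delta\sS+\sS\check\delta=1$ on cochains of positive \v Cech degree. Define $\tilde v^{q-1}=v^{q-1}$ and $\tilde v^{j-1}=v^{j-1}-d\sS\tilde v^j$. We show by descending induction that
$$
d\tilde v^j=c^j,\qquad\check\delta\tilde v^j=0,\qquad\|\tilde v^j\|\le C\Lambda^q\ell^{j+1}\|z\|.
$$
The first identity is clear. The second follows from $\check\delta\tilde v^{j-1}=c^j-d\check\delta\sS\tilde v^j=c^j-d\tilde v^j$. The estimate follows from $\|d\sS\tilde v^j\|\le C\ell^{-1}\|\tilde v^j\|+C\|c^j\|$. Thus $\tilde v^0$ is a global primitive of $z$ on $A$, with the required bound.
\end{proof}

For real numbers $a<b$, let $A(a,b)=\{x\in M:a<r(x)<b\}$. Put $C_1=6\cdot2^{n+1}$.

\begin{proposition}\label{prop.main}
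For every $\eps>0$ there is $\ell_0>0$ with the following property. If $0\le a<b$ and $0<\ell\le\min(\ell_0,b)$, then the pair $(A(a,b),A(a-C_1\ell,b+C_1\ell))$ is
$$
\big(C\ell\max(a,\ell)^{-\eps},\ C(b/\ell)^n\big)\text{-solvable.}
$$
\end{proposition}

\begin{proof}
We may assume that $A=A(a,b)$ is nonempty. Let $\{x_i\}$ be a maximal $\ell$-separated subset of $A$. By (D3), it has at most $C(b/\ell)^n$ points. If $r(x_i)\ge4\ell$, put
$$
U_i^j=M\cap B\big(x_i,(3-\tfrac{j}{n+1})\ell\big).
$$
Replace all the points $x_i$ that lie within $4\ell$ of a point $s\in\Sigma$ by a single index, with
$$
U_s^j=M\cap B(s,6\cdot2^{n+1-j}\ell).
$$
This second case occurs only if $a<4\ell$. For small $\ell_0$, the sets $U^0_s$ are pairwise disjoint. All our sets lie in $A(a-C_1\ell,b+C_1\ell)$, and each meets a bounded number of the others. The balls $B(x_i,\ell)$ and $B(s,5\ell)$ cover $A$, so there is a partition of unity as in Lemma \ref{lem.glue}.

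If a tuple $I$ involves only one index $s\in\Sigma$, Theorem \ref{thm.tip} applies to the pair $(U_I^{j+1},U_I^j)$. Any other nonempty $U_I^0$ lies in a ball of radius $3\ell$ on which $r\ge\max(a,\ell)/4$. By \eqref{eq.loj}, Proposition \ref{prop.local} applies to $U_I^{j+1}$ with
$$
\tau=\min\big(c\max(a,\ell)^\kappa,\ \ell/(n+1)\big),
$$
and $(U_I^{j+1})^\tau\subset U_I^j$. All these sets belong to one definable family, parametrized by centers and radii. Also $\ell/\tau\le C\max(a,\ell)^{-\kappa}$.

The exponents in Theorem \ref{thm.tip} and Proposition \ref{prop.local} are arbitrary. So Lemma \ref{lem.glue} applies with $\Lambda=C\max(a,\ell)^{-\eps/n}$.
\end{proof}

\begin{theorem}\label{thm.finite}
Let $X$ be a compact subanalytic set with isolated singularities, as in Section \ref{sec.ex}, and let $M=X\smallsetminus\Sigma$. Then $H^q_{(p)}(M)$ is finite dimensional for all $q$ and all $1\le p\le\infty$. Its dimension is bounded independently of $p$. The operator $d$ on $L^p$, with its maximal domain, has closed range.
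\end{theorem}

\begin{proof}
In Proposition \ref{prop.main}, take $a=0$, take $b$ larger than the diameter of $X$, and fix $\ell$. Then $(M,M)$ is $(C,C)$-solvable, which bounds the dimension. The range of $d$ is the image of a closed operator and has finite codimension in the Banach space $Z^q_p(M)$. Hence it is closed.
\end{proof}

\section{Spectral properties\label{sec.spec}}

Let $g$ be any smooth metric on $M$ that is uniformly equivalent to the induced one. Let $d$ have its maximal domain in $L^2$, and let $d^*$ be its Hilbert space adjoint. The \emph{Hodge Laplacian} $\Delta_q$ is the self-adjoint operator on $q$-forms associated with
$$
\cE(u)=\|du\|^2+\|d^*u\|^2,\qquad u\in\cD=\dom d\cap\dom d^*.
$$
Let $\cN_q(\lambda)$ be the rank of its spectral projection onto $[0,\lambda]$. If $\cE(u)>\lambda\|u\|^2$ for all nonzero $u$ in a subspace of $\cD$ of codimension $\nu$, then $\cN_q(\lambda)\le\nu$.

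\begin{lemma}\label{lem.form}
Suppose that $(A,A')$ and $(A',A'')$ are $(s,\nu)$-solvable for the metric $g$. Let $F\subset A$ lie at positive distance from $M\smallsetminus A$. Among the $q$-forms $u\in\cD$ that vanish outside $F$, there is a subspace of codimension at most $2\nu$ on which $\|u\|^2\le4s^2\cE(u)$.
\end{lemma}

\begin{proof}
After $\nu$ linear conditions, $du=dv$ on $A'$ with $\|v\|\le s\|du\|$. After $\nu$ more, $u-v=dw$ on $A$ with $\|w\|\le s(\|u\|+s\|du\|)$. Choose a Lipschitz function $0\le\chi\le1$ that equals $1$ near $F$ and is supported in $A$. Then $\chi w\in\dom d$, and
$$
\|u\|^2=(u,v)+(d^*u,\chi w)\le s\|u\|\big(\|du\|+\|d^*u\|\big)+s^2\|du\|\,\|d^*u\|.
$$
This implies the stated inequality.
\end{proof}

\begin{theorem}\label{thm.weyl}
Under the assumptions of Section \ref{sec.ex}, the operator $\Delta_q$ has discrete spectrum for every $0\le q\le n$. If $v_n$ denotes the volume of the unit ball of $\RR^n$, then
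$$
\cN_q(\lambda)\sim\binom nq\frac{v_n\vol_g(M)}{(2\pi)^n}\,\lambda^{n/2},\qquad\lambda\to\infty.
$$
\end{theorem}

\begin{proof}
The volume of $M$ is finite, since $M$ is bounded and definable. Take $\eps=1/4$. Apply Proposition \ref{prop.main} twice, starting from $A(a/2,2b)$, and then Lemma \ref{lem.form}. After decreasing $\ell_0$, we obtain the following statement for $0<\ell\le\min(\ell_0,b)$. Among the forms in $\cD$ that vanish outside $\{a\le r\le b\}$, there is a subspace of codimension at most $C(b/\ell)^n$ on which
\begin{equation}\label{eq.count}
\|u\|^2\le C\ell^2\max(a,\ell)^{-1/2}\cE(u).
\end{equation}
Take $a=0$ and $b$ large, and let $\ell\to0$. This shows that $\cN_q(\lambda)$ is finite for every $\lambda$, so the spectrum is discrete.

Fix a small $\rho$ such that $\Omega=\{r\ge\rho/2\}$ has smooth boundary. Let $\cN_\Omega$ be the counting function of the Hodge Laplacian on $q$-forms on $\Omega$, with Dirichlet conditions on all components. It satisfies the classical Weyl law, and $\cN_q\ge\cN_\Omega$. Letting $\rho\to0$ gives the lower bound.

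For the upper bound, let $\lambda$ be large and choose $J$ with $2^{-J}\rho$ comparable to $\lambda^{-1/4}$. Choose smooth functions $\chi_0,\dots,\chi_J$ of $r$ with $\sum\chi_j^2=1$ and $\sum|d\chi_j|^2\le C\lambda^{1/2}$. We take $\chi_0$ supported in the interior of $\Omega$, and $\chi_J$ supported in $\{r\le2^{1-J}\rho\}$. For $0<j<J$, we take $\chi_j$ supported in $\{2^{-1-j}\rho\le r\le2^{1-j}\rho\}$. The IMS localization formula gives
\begin{equation}\label{eq.ims}
\cE(u)\ge\sum_j\cE(\chi_ju)-C\lambda^{1/2}\|u\|^2.
\end{equation}
Put $\lambda'=\lambda+C\lambda^{1/2}$, with the same $C$. For each $j$ we impose linear conditions under which $\cE(\chi_ju)>\lambda'\|\chi_ju\|^2$, unless $\chi_ju=0$.

For $j=0$, the form $\chi_0u$ lies in $H^1_0(\Omega)$ by ellipticity. So $\cN_\Omega(\lambda')$ conditions suffice.

For $0<j<J$, use \eqref{eq.count} with $b=2^{1-j}\rho$, $a=b/4$ and $\ell=c\lambda^{-1/2}b^{1/4}$, where $c$ is small. This requires at most $Cb^{3n/4}\lambda^{n/2}$ conditions. The sum over $j$ is at most $C\rho^{3n/4}\lambda^{n/2}$, with $C$ independent of $\rho$.

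For $j=J$, use \eqref{eq.count} with $a=0$ and $\ell=c\lambda^{-2/3}$. This requires at most $C\lambda^{5n/12}$ conditions.

By \eqref{eq.ims}, we conclude that
$$
\cN_q(\lambda)\le\cN_\Omega(\lambda')+C\rho^{3n/4}\lambda^{n/2}+C\lambda^{5n/12}.
$$
Divide by $\lambda^{n/2}$, let $\lambda\to\infty$, and then let $\rho\to0$.
\end{proof}

The same estimates are uniform in families of nonsingular sets.

\begin{theorem}\label{theorem.placeholder}\label{thm.uniform}
Consider a definable family of compact smooth $n$-dimensional submanifolds $M$ without boundary in the unit ball of $\RR^N$, with their induced metrics. For every $\eps>0$ there is $C$ with the following property. If $\tau_M\ge\tau$ on $M$, where $0<\tau\le1$, then the eigenvalues of $\Delta_q$ satisfy
$$
\lambda_j\ge C^{-1}\tau^{\eps}j^{2/n}\qquad\text{for all }j\ge C.
$$
\end{theorem}

\begin{proof}
For $0<\ell\le1$, cover $M$ by balls as in the proof of Proposition \ref{prop.main}. There are now no sets $U_s^j$. Apply Proposition \ref{prop.local} with $\min(\tau,\ell/(n+1))$ in place of $\tau$. Lemma \ref{lem.glue} then shows that $(M,M)$ is $(C\ell\tau^{-\eps/2},C\ell^{-n})$-solvable. By Lemma \ref{lem.form}, at most $C_2\ell^{-n}$ eigenvalues are smaller than $c\tau^\eps\ell^{-2}$. For $j\ge2C_2$, choose $\ell=(2C_2/j)^{1/n}$.
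\end{proof}

\section{Examples II: Applications\label{sec.app}}

As Example \ref{ex.horn} shows, the Laplacian can have several natural self-adjoint extensions. Our results carry over to the usual ones.

\begin{corollary}\label{cor.ext}
Let $M$ be as in Section \ref{sec.ex}.

(i) There is an orthogonal decomposition $L^2=\ker\Delta\oplus\operatorname{ran}d\oplus\operatorname{ran}d^*$, and $\ker\Delta_q\cong H^q_{(2)}(M)$.

(ii) The Friedrichs extension of the Laplacian on compactly supported $q$-forms has discrete spectrum and satisfies the Weyl law of Theorem \ref{thm.weyl}.

(iii) If $M$ is orientable, the same holds for the Laplacian of the minimal extension of $d$.
\end{corollary}

\begin{proof}
Part (i) holds because $d$ has closed range. The form domain in (ii) is contained in $\cD$ and contains every $H^1_0(\Omega)$, so (ii) follows from the min-max principle. The Hodge star conjugates the operator in (iii) to $\Delta_{n-q}$.
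\end{proof}

\begin{example} {\em Projective varieties:}\
Real and complex projective spaces embed as real algebraic submanifolds of Euclidean spaces, by sending a line to its orthogonal projection. Any two smooth metrics on a projective space are uniformly equivalent. So Theorems \ref{thm.finite} and \ref{thm.weyl} and Corollary \ref{cor.ext} apply to every real or complex projective variety with isolated singularities, for any ambient metric. In particular, the three middle degrees need not be excluded from the discreteness theorem of \cite{GL}, and the complex structure is not needed for it.
\end{example}

\begin{example} {\em Hypersurfaces of bounded degree:}\
The zero sets in the unit ball of $\RR^{n+1}$ that are compact, nonsingular, and defined by a polynomial of degree at most $D$ form a semialgebraic family. Let $\tau\le1$ be a lower bound for the reach of one of them. By Theorem \ref{thm.uniform}, its Hodge Laplacian has at most $C$ eigenvalues below $\tau^\eps/C$, where $C$ depends only on $n$, $D$ and $\eps$.
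\end{example}

We do not know whether the factor $\tau^\eps$ in Theorem \ref{thm.uniform} can be removed. The same loss is what restricts our method to isolated singularities. Along a singular stratum of positive dimension, the boxes of a cubical chart no longer shrink in every direction, so no power of $r$ is left to absorb it.

\end{document}
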